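\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{innerthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\newtheorem{innercor}{Corollary}
\newenvironment{customcor}[1]{\renewcommand\theinnercor{#1}\innercor}{\endinnercor}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
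\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\Quot}{\mathrm{Quot}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Logarithmic Quot spaces as weighted flips]{Logarithmic Quot spaces as weighted flips and their Donaldson--Thomas wall-crossing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the logarithmic Quot space of a projective simple normal crossings pair is obtained from Grothendieck's Quot scheme by weighted flips and logarithmic alterations. There is no restriction on the pair or on the dimension of the quotients. The components of the boundary are removed one at a time, and each intermediate space is a proper Deligne--Mumford moduli stack of quotients on expansions. The key ingredient is a construction of line bundles on logarithmic Quot spaces that are positive on rational curves. As an application, we obtain a wall-crossing formula comparing logarithmic and ordinary Donaldson--Thomas invariants of threefolds.
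\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective complex variety with a simple normal crossings divisor $D=D_1+\dots+D_r$, and let $E$ be a coherent sheaf transverse to $D$. The \emph{logarithmic Quot space} $\Quot(X|D)$ parametrizes pairs $(\cX,E\twoheadrightarrow F)$ where
\begin{enumerate}
\item $\cX$ is an expansion of $X$ along $D$,
\item $F$ is a logarithmically flat quotient of the pullback of $E$ to $\cX$,
\end{enumerate}
up to refinement of the expansion. It was constructed by Li--Wu \cite{LW} for smooth $D$, by Maulik--Ranganathan \cite{MR24} for curves, and by Kennedy-Hunt \cite{KH} in general. Its boundedness is due to Kennedy-Hunt--Ranganathan \cite{KHR}. After a polyhedral choice it is represented by a Deligne--Mumford stack, which we call a \emph{model}. Section~\ref{sec:background} recalls the definitions.

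Arena and Song \cite{AS} showed that the logarithmic Hilbert scheme of points on a pointed curve is an iterated weighted blow-up of the symmetric product. They propose to relate logarithmic moduli spaces to classical ones in general by wall-crossing between proper open substacks of a larger moduli stack. They ask in particular for such intermediate spaces for linear systems on toric surfaces, and for comparison formulas between enumerative invariants. We carry out this proposal for all logarithmic Quot spaces of pairs. In general the logarithmic space does not map to the classical one, so blow-ups give way to flips.

\begin{customthm}{A}\label{thm:main}
Write $D=D_1+D'$. Let $\sQ\subset\Quot(X|D)$ and $\sQ'\subset\Quot(X|D')$ be finite unions of connected components. After enlarging both by finitely many components, without introducing new Hilbert polynomials, there is a sequence of proper Deligne--Mumford stacks
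\[M_0\dashrightarrow M_1\dashrightarrow\cdots\dashrightarrow M_\ell\]
with the following properties.
\begin{enumerate}
\item $M_0$ is a model of $\sQ$, and $M_\ell$ is a model of $\sQ'$.
\item The $M_i$ are open in a single algebraic stack. It parametrizes quotients on expansions that are transverse to the whole boundary, except possibly the last copy of $D_1$. Every $M_i$ contains the open locus in $\sQ$ of quotients on $X$ itself that are transverse to $D$.
\item $M_{i-1}$ and $M_i$ are related by a weighted flip. In particular, they have a common weighted blow-up.
\end{enumerate}
\end{customthm}

Weighted flips are defined in Section~\ref{sec:flips}. Whenever the quotients with given numerical invariants form finitely many components, as in \cite{LW,MR24}, we may take $\sQ$ and $\sQ'$ to consist of all of them. Removing every component of $D$ in turn gives the following.

\begin{customcor}{B}\label{cor:main}
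Every connected component of $\Quot(X|D)$ has a model that is obtained from Grothendieck's Quot scheme, with the same Hilbert polynomial, by $r$ rounds of the flips of Theorem~\ref{thm:main}. Between rounds one only changes the model by logarithmic alterations, and adds or discards connected components.
\end{customcor}

For points on a curve the flips are the blow-ups of \cite{AS}; see Section~\ref{sec:example}. For divisors on a toric surface, the corollary interpolates between the logarithmic linear system of \cite{KH21} and the ordinary one.

\subsection{Positivity}
The intermediate spaces come from the deformation of $X$ to the normal cone of $D_1$. The logarithmic Quot space of this family carries a $\Gm$-action, and we show that models of $\Quot(X|D)$ and $\Quot(X|D')$ are two of its geometric quotients. To pass from one to the other by flips, we need to know that the $\Gm$-orbits do not form cycles. This is the main difficulty. An ample bundle on $X$ is not ample on an expansion, so Grothendieck's Pl\"ucker bundle is of no direct use. Moreover, when $D$ is singular the expansions involve polyhedra of arbitrary slope. We resolve this with the following result.

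\begin{customthm}{C}\label{thm:positive}
Let $S$ be a Deligne--Mumford logarithmic stack of finite type with a monomorphism to $\Quot(X|D)$. There are a logarithmic alteration $S'\to S$ and line bundles $\theta,\eta$ on $S'$ such that, on every non-constant map $\PP^1\to S'$,
\[\deg\theta>0,\qquad\text{or}\qquad \deg\theta=0\ \text{ and }\ \deg\eta>0 .\]
If $\Gm$ acts compatibly on $(X|D)$, $E$ and $S$, then $\theta$ and $\eta$ may be taken equivariant.
\end{customthm}

The proof, in Section~\ref{sec:positive}, makes $F$ polarize its own expansion. Determinants of cohomology of generic slices of $F$ of codimension $j$ produce a polarization that controls the slices of codimension $j-1$. We descend from $j=\dim X+1$ to $j=0$.

\subsection{Donaldson--Thomas invariants}
Let $X$ be a threefold, and let $\sQ$ and $\sQ'$ be the logarithmic Hilbert spaces of curves of class $\beta$ and Euler characteristic $\chi$. Write $Z_i$ for the center of the $i$-th flip.

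\begin{customthm}{D}\label{thm:DT}
The stacks $M_i$ and $Z_i$ carry virtual classes, and those of $M_0$ and $M_\ell$ are the classes of Maulik--Ranganathan. For every product $\alpha$ of descendent classes,
\[\langle\alpha\rangle^{X|D'}_{\beta,\chi}-\langle\alpha\rangle^{X|D}_{\beta,\chi}=\sum_{i=1}^{\ell}\Res_{z=0}\int_{[Z_i]^{\vir}}\frac{\alpha}{e(N_i^{\vir})}.\]
\end{customthm}

Iterating, the logarithmic descendent invariants of $(X|D)$ equal the ordinary invariants of $X$ minus a finite sum of wall-crossing terms.

\subsection{Related work}
The pattern of Theorem~\ref{thm:main} comes from \cite{AS}. For points, GIT quotients of Hilbert schemes of expansions were studied by Gulbrandsen--Halle--Hulek \cite{GHH}. Factoring a map through the quotients of a $\Gm$-action goes back to Bia\l ynicki-Birula--Sommese \cite{BBS}, Thaddeus \cite{Tha} and W\l odarczyk \cite{Wlo}, and we use the virtual version of Kiem--Li \cite{KL}. Localization on the deformation to the normal cone is a standard tool in the relative theory of a smooth divisor; see \cite{MP}. Section~\ref{sec:positive} adapts Mumford's induction on hyperplane sections \cite{Mum}, Koll\'ar's use of nef vector bundles \cite{Kol}, and the polarized toric families of Gelfand--Kapranov--Zelevinsky and Alexeev \cite{GKZ,Ale}.

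\subsection{Future directions}
Our walls depend on the choice of a model, and we do not describe the chambers by explicit numerical inequalities. Such a description would help in evaluating the residues in Theorem~\ref{thm:DT}. We also do not treat stable pairs, since Section~\ref{sec:positive} uses that $E\to F$ is surjective.

\section{Background on logarithmic Quot spaces}\label{sec:background}

\subsection{Conventions}
Logarithmic structures are fine and saturated. A \emph{linear function} $\varphi$ on a logarithmic stack is a section of $\overline M^{\mathrm{gp}}$, and $\cO(\varphi)$ is its line bundle. On $X$ we have linear functions $x_i$ with $\cO(x_i)=\cO(D_i)$. In monomials, $x_i$ also denotes the equation of $D_i$.

A \emph{logarithmic alteration} is a composition of logarithmic modifications and root constructions. It is a proper surjective monomorphism of logarithmic stacks, and the action of a connected group lifts to it. After an alteration of the base, a piecewise linear function becomes linear and a family of expansions becomes flat with reduced fibers \cite{Mol}. We make such alterations freely.

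\subsection{Expansions and initial degenerations}
An \emph{expansion} over $S$ is a logarithmic modification $\cX\to X\times S$. Each one is dominated by an expansion that comes from subdividing the orthant $\RR^r_{\ge0}$ with coordinates $x_i$, and we use only these. A sheaf on $\cX$ is \emph{logarithmically flat} if it is flat over the relative Artin fan of $\cX/S$. A \emph{logarithmic quotient} is a surjection $E\to F$ on an expansion with $F$ logarithmically flat and flat over $S$. Two are identified if they agree on a common refinement.

Let $S=(\Spec K,\mathbb N)$ be a standard logarithmic point, with $K$ algebraically closed. We allow rescaling of $\mathbb N$. An expansion is then a rational polyhedral decomposition $\cP$ of $\RR^r_{\ge0}$. For a rational point $w$, put $I=\{i:w_i>0\}$. Any expansion with a vertex at $w$ has a stratum $O_w$, which is a $\Gm^I$-torsor over the locally closed stratum of $X$ indexed by $I$. The \emph{initial degeneration} $F_w$ is the pullback of $F$ to $O_w$. If $w$ is in the relative interior of a cell of $\cP$, the cocharacters parallel to that cell span a subtorus $T_w(\cP)\subset\Gm^I$. We say that $F$ is \emph{adapted to $\cP$} if the quotient $F_w$ is $T_w(\cP)$-invariant for all $w$.

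We use two foundational results from \cite{KH,KHR}.

\begin{enumerate}
\item[(Q1)] The functor of logarithmic quotients has logarithmic modifications that are Deligne--Mumford stacks, and these are proper once numerical data are fixed. We need only the consequence that each connected component has a proper such modification.
\item[(Q2)] A logarithmic quotient over a standard logarithmic point is represented on the expansion given by $\cP$ if and only if it is adapted to $\cP$. The stratification of $\RR^r_{\geq 0}$ that records these invariances is the \emph{tropical support}. It varies continuously in families, and a family is represented on an expansion that subdivides its tropical support.
\end{enumerate}

A \emph{model} is a Deligne--Mumford logarithmic stack with a monomorphism to the functor that has a common alteration with one of the stacks in (Q1). When we identify two moduli problems, we mean that their sufficiently fine models are identified.

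Call $F$ \emph{standard} if, for each $i$, the quotient $F_w$ is invariant under the $i$-th coordinate cocharacter whenever $w_i\gg0$. This depends only on the asymptotic part of the tropical support, so it is an open and closed condition. We write $\Quot(X|D)$ for the standard locus, which is the space considered in \cite{LW,MR24}. Nothing is lost, because any component of the space in \cite{KH} is standard for some blow-up of $X$ along strata.

\begin{lemma}\label{lem:toric}
Let $\pi:\cX\to\cX'$ be a refinement of expansions over a standard logarithmic point. Let $G$ be logarithmically flat on $\cX'$, and let $N=\cO(-\varphi)$ on $\cX$ with $\varphi$ concave. Then $\pi_*\cO=\cO$ and $R\pi_*(\pi^*G\otimes N)=G\otimes\pi_*N$.
\end{lemma}

\begin{proof}
Locally on $\cX'$, the map $\pi$ is pulled back from the special fiber of a proper birational toric morphism over $\A^1$, along a map over which $G$ is flat. On the toric total space, $\cO$ pushes forward to $\cO$, and $N$ has no higher direct images by Demazure vanishing. Both facts pass to the special fiber, which is a principal divisor. Now apply base change, using the flatness of $G$.
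\end{proof}

\section{Construction of the intermediate spaces}\label{sec:interm}

\subsection{Chambers}
Let $\cB$ be a proper Deligne--Mumford stack with a $\Gm$-action. For a point $\xi$, let $\xi_0$ and $\xi_\infty$ be the limits of $\lambda\cdot\xi$ in the coarse space as $\lambda\to0$ and $\lambda\to\infty$. For connected components $Z,Z'$ of the fixed locus, write $Z\to Z'$ if some non-fixed $\xi$ has $\xi_0\in Z$ and $\xi_\infty\in Z'$. The action is \emph{acyclic} if this directed graph has no cycles or loops.

A set $\cS$ of fixed components is a \emph{lower set} if $Z\to Z'$ and $Z'\in\cS$ imply $Z\in\cS$. We also write $\cS$ for the union of its members. Its \emph{chamber} is
\[\cB_\cS=\{\xi:\ \xi_0\in\cS,\ \xi_\infty\notin\cS\}.\]
The following is a version of the quotients in \cite{BBS}.

\begin{lemma}\label{lem:chamber}
The sets $\{\xi_0\in\cS\}$ and $\{\xi_\infty\notin\cS\}$ are open, and $[\cB_\cS/\Gm]$ is a proper Deligne--Mumford stack.
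\end{lemma}

\begin{proof}
Let $\xi$ be a point of the coarse space over a complete discrete valuation ring $R$ with uniformizer $\varpi$ and algebraically closed residue field. Its orbit defines a rational map from $\PP^1\times\Spec R$. The points of indeterminacy are fixed, so the map is resolved by successively blowing up fixed points. The special fiber becomes a chain of rational curves. They are indexed by finitely many rational numbers $a$, including $0$, and the curve indexed by $a$ maps onto the orbit closure of the specialization of $\varpi^a\cdot\xi$. The image of the chain starts in the fixed component that contains $\xi_0$ for the generic point. It ends in the one that contains $\xi_\infty$.

Since $\cS$ is a lower set, the two sets in the statement are therefore stable under generization. They are constructible, because the limits are given by rational maps on each irreducible subvariety. Hence they are open.

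Suppose that the generic point lies in $\cB_\cS$. Then exactly one curve of the chain starts in $\cS$ and ends outside it. Let $a$ be its index. A translate $g\cdot\xi$, with $g$ defined over a finite extension of the fraction field, specializes to a point of the chain. That point lies in $\cB_\cS$ exactly when $g$ has valuation $a$. This is the valuative criterion for the quotient. The stabilizers are finite because $\cB_\cS$ has no fixed points.
\end{proof}

\subsection{The cobordism}
Write $D=D_1+D'$ and put
\[W=\mathrm{Bl}_{D_1\times0}(X\times\PP^1).\]
Its boundary $\partial W$ is the fiber over $0$ together with the preimage of $D'$. The strict transform $\widetilde D_1$ of $D_1\times\PP^1$ is \emph{not} part of the boundary. Give $\PP^1$ the logarithmic structure at $0$, and let $\Gm$ act on $W$ by scaling $\PP^1$.

\begin{definition}
The \emph{cobordism} $\sB$ parametrizes a logarithmic map $t:S\to\PP^1$ together with a standard logarithmic quotient of $E$ on $W_t=W\times_{\PP^1}S$.
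\end{definition}

Let $h$ be the linear function on $S$ defined by $t$. Expansions of $W_t$ correspond to subdivisions of the slab $\{x_1\le h\}\subset\RR^r_{\ge0}$. We call the face $x_1=h$ the \emph{last level}. It carries $\widetilde D_1$, the last copy of $D_1$, along which no transversality is imposed. We assume from now on that $F\neq0$, the other case being trivial.

\begin{proposition}\label{prop:cobordism}
Every connected component of $\sB$ has a proper model with a $\Gm$-action. This model has an equivariant monomorphism to $\Quot(W|\partial W)$.
\end{proposition}

\begin{proof}
The strict transform of the diagonal in $\mathrm{Bl}_{(0,0)}(\PP^1\times\PP^1)$ is a strict Cartier divisor. Hence, on a fine enough expansion of $W\times S$, the graph of $t$ cuts out a strict closed subscheme, which is an expansion of $W_t$. Every expansion of $W_t$ is dominated by one of this form. A quotient on this subscheme is logarithmically flat if and only if its pushforward is.

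So $\sB$ is the locus in $\Quot(W|\partial W)\times\PP^1$ where the ideal of the graph annihilates $F$. On a fine enough model this is a closed condition, since $F$ is flat and proper over the base. Properness follows from (Q1). The action lifts to the model because it preserves tropical supports.

Finally, $F$ determines $t$. Indeed, if $F$ lies on the graphs of both $t$ and $t'$, then $t$ and $t'$ have the same tropicalization. A local equation for $t=t'$ then annihilates $F$, which is faithfully flat over $S$, so that equation vanishes.
\end{proof}

\subsection{The two ends}
Fix a proper model $\cB$ of a finite union of components of $\sB$. Let $\cB^{\tr}$ be the open substack over $\A^1$ on which $F$ remains logarithmically flat when $\widetilde D_1$ is added to the boundary. Let $\cS^{\log}$ be the set of fixed components that meet $\cB^{\tr}$. Let $\cS'$ be the set of all fixed components over $0\in\PP^1$.

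\begin{proposition}\label{prop:ends}
Both $\cS^{\log}\subset\cS'$ are lower sets. The stacks $[\cB_{\cS^{\log}}/\Gm]$ and $[\cB_{\cS'}/\Gm]$ are models of finite unions of components of $\Quot(X|D)$ and $\Quot(X|D')$ respectively. Every connected component of either space arises in this way from one connected component of $\sB$.
\end{proposition}

\begin{proof}
The chamber $\cB_{\cS'}$ is the preimage of $\Gm\subset\PP^1$. Its quotient is the fiber over $1$, where $W_t$ is the pair $(X|D')$. This proves the claims about $\cS'$.

Once $\widetilde D_1$ is added to its boundary, $W|_{\A^1}$ is the logarithmic modification of $(X|D)\times\A^1$ along the wall $x_1=h$. A subdivision of the slab then becomes a subdivision of the orthant, by adding vertical prisms over the last level. So a point of $\cB^{\tr}$ is a standard logarithmic quotient of $(X|D)$, together with $t$.

For such a quotient, let $\tau\ge0$ be the least number such that $F_w$ is invariant under the first coordinate cocharacter whenever $w_1>\tau$. It is finite because $F$ is standard. By (Q2), $\tau$ is a continuous piecewise linear function in families, and $F$ is represented on an expansion that consists of prisms above height $h$ if and only if $h\geq\tau$. Thus the transverse locus of $\sB$ is
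\[\{h\ge\tau\}\subset\Quot(X|D)\times\A^1 .\]

Let $M$ be a model of the relevant components of $\Quot(X|D)$ on which $\tau$ is linear. The subfunctor $\{h\geq\tau\}$ of $M\times\A^1$ is the total space $\mathbb L$ of the line bundle $\cO(-\tau)$. Here $\Gm$ scales the fibers, and $\{h=\tau\}$ is the complement of the zero section. So $\cB^{\tr}$ and $\mathbb L$ have a common equivariant alteration. This gives the last assertion, since $\mathbb L$ is connected when $M$ is.

On a cone of $\cB^{\tr}$, the function $\tau$ is a maximum of heights of vertices. So $h-\tau$ is concave and non-negative, and its zero set is a union of faces. Hence $\{h=\tau\}$ is an open substack $U\subset\cB^{\tr}$. The subfunctor $\{h=\tau\}$ is a $\Gm$-torsor over $\Quot(X|D)$, so $[U/\Gm]$ is a model.

It remains to see that $U=\cB_{\cS^{\log}}$. Comparison with $\mathbb L$ through the common alteration gives three facts:
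\begin{enumerate}
\item the fixed locus of $\cB^{\tr}$ is proper, so it is a union of fixed components of $\cB$;
\item every $\xi\in\cB^{\tr}$ has $\xi_0\in\cB^{\tr}$;
\item a point $\xi\in\cB^{\tr}$ has $\xi_\infty\in\cB^{\tr}$ if and only if $\xi\notin U$.
\end{enumerate}
Conversely, if $\xi_0$ or $\xi_\infty$ lies in the invariant open set $\cB^{\tr}$, then so does $\xi$. It follows that $\cS^{\log}$ is a lower set with chamber $U$.
\end{proof}

The intermediate spaces will be the stacks $[\cB_\cS/\Gm]$ with $\cS^{\log}\subset\cS\subset\cS'$.

\section{The example of points on a curve}\label{sec:example}

Let $X=C$ be a curve and $D=p$, and consider subschemes of length $n$. We may take $\cB$ to be the Li--Wu Hilbert stack of $W\to\PP^1$, which is smooth. A point over $0$ is fixed exactly when all the points on the last bubble lie at its endpoint $\tilde p$. So the fixed components over $0$ are
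\[Z_i\cong\Hilb^{n-i}(C|p),\qquad 0\le i\le n,\]
where $i$ is the multiplicity at $\tilde p$.

Suppose that $\xi$ has multiplicity $a$ at $\tilde p$ and length $b$ on the last bubble. Then $\xi_0\in Z_a$ and $\xi_\infty\in Z_b$. So the action is acyclic. The chamber of $\{Z_0,\dots,Z_i\}$ is given by $a\le i<b$, where the second inequality is dropped if there is no bubble. This is the stability condition that defines $\Hilb^n(C|p)_{\le i}$ in \cite{AS}.

The normal bundle of $Z_i$ has weight $1$ in the direction that smooths the last node. It has weights $-1,\dots,-i$ in the directions that move the $i$ points. As there is only one positive weight, the flip is a blow-down with weights $(1,\dots,i)$.

In this example the integer $i$ orders the walls. The next section provides a substitute for it in general.

\section{Positivity on logarithmic Quot spaces}\label{sec:positive}

Throughout this section, $S$ is a Deligne--Mumford logarithmic stack of finite type that carries a logarithmic quotient $F$. After twisting, $F$ is a quotient of $\cO^{\oplus k}$. Fix a line bundle $L$ on $X$ such that $L$ and all $L(-D_i)$ are very ample. \emph{Curves} are smooth and projective over an algebraically closed extension of $\mathbb C$. A line bundle is \emph{nef} if it has non-negative degree on every map from a curve.

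\subsection{Polarizations}
A \emph{tropical polynomial} over $S$ is a function
\[\psi(x)=\min_u\,(\gamma_u+\langle u,x\rangle),\]
where $u$ runs over a finite subset of $\ZZ^r$ and the $\gamma_u$ are linear functions on $S$. Its domains of linearity define a logarithmic modification $Y_\psi\to(\PP^1)^r\times S$ and an expansion $\cX_\psi\to X\times S$. We use $\psi$ also to denote this decomposition.

\begin{definition}
A \emph{polarization} is a pair $(\psi,\cL)$, with $\cL$ a line bundle on $S$, such that $\cL(-\psi)$ is nef on $Y_\psi$.
\end{definition}

Polarizations can be added. The basic example is $\psi_0=\sum_i\min(x_i,0)$ with $\cL=\cO$, which gives $\cO(1,\dots,1)$.

\begin{lemma}\label{lem:monomials}
Let $(\psi,\cL)$ be a polarization that has $\psi_0$ as a summand. After altering $S$ and passing to a multiple, the following holds for $m\gg0$. For each lattice point $u$ of the Newton polytope of $\psi$, put
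\[\gamma_u=\max_{x\in\RR^r}\,(\psi(x)-\langle u,x\rangle),\qquad \cL_u=\cL(-\gamma_u).\]
Then every $\cL_u$ is nef, and the monomials $x^u$ define a closed embedding
\[\cX_\psi\hookrightarrow\PP(\cN),\qquad \cN=\bigoplus_u\cL_u\otimes H^0\big(X,L^m(-u\cdot D)\big),\]
under which $\cO(1)$ restricts to $A=L^m\otimes\cL(-\psi)$.
\end{lemma}

\begin{proof}
We may assume that the vertices of $\psi$ are linear functions on $S$, and that the cells of the dual subdivision are normal lattice polytopes. Then the $\gamma_u$ are linear, and the monomials embed $Y_\psi$ over $S$. Locally on $X$, the expansion $\cX_\psi$ is the pullback of $Y_\psi$ along the equations $X\to\A^r$ of the $D_i$. So the embedding exists once all $L^m(-u\cdot D)$ are very ample.

Let $C\to S$ be a curve, and consider the dual subdivision at its generic point. A vertex $u$ corresponds to a torus-fixed section of $Y_\psi$ over $C$. The monomial $x^u$ vanishes nowhere on this section, so $\cL(-\psi)$ restricts to $\cL_u$ there. Hence $\deg\cL_u\ge0$.

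Any other $u$ is a rational convex combination $\sum a_ju_j$ of the vertices of its cell. The function $\sum a_j\gamma_{u_j}-\gamma_u$ is non-negative and vanishes at the generic point. So a multiple of it defines an effective divisor on $C$, and $\deg\cL_u\ge\sum a_j\deg\cL_{u_j}\ge0$.
\end{proof}

\subsection{Slices}
We slice $F$ by sections of a line bundle $H$, taken from a vector space $V$ that generates $H$. There are finitely many \emph{types} of slice.
\begin{enumerate}
\item \emph{Fixed types.} Here $H$ is $L$ or $L(-D_i)$, and $V=H^0(X,H)$. We put $g=0$.
\item \emph{The moving type in direction $i$.} This depends on a logarithmic point $y$ of the toric $\PP^1$, whose tropicalization $c$ we call the \emph{level}. We put $g=\min(x_i-c,0)$ and $H=L(-g)$. The sections are $a+b\,x_i/y$, with $(a,b)\in V=H^0(L)\oplus H^0(L(-D_i))$.
\end{enumerate}
On $O_w$, a moving section restricts to $a$ if $w_i>c$, and to $b$ if $w_i<c$. The pair $(g,\cO)$ is a polarization, since $\cO(-g)$ is generated by $1$ and $x_i/y$.

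A \emph{$j$-slice} of $F$ is a quotient $F/(s_1,\dots,s_j)F$, for a tuple of types $\nu=(\nu_1,\dots,\nu_j)$ and sections $s_l\in V_l$. A generic section avoids the associated points of the restriction of a given sheaf to each stratum. So over a standard logarithmic point, generic $s_1,\dots,s_j$ form a regular sequence on $F$, and the slice is logarithmically flat.

\begin{definition}
A polarization $(\psi,\cL)$ that has $\psi_0$ as a summand \emph{resolves $j$-slices} if the following holds. Over every standard logarithmic point of $S$, and for all types and levels, the generic $j$-slice is adapted to $\psi+g_1+\dots+g_j$.
\end{definition}

If $j>\dim X$, the generic $j$-slice is zero, so $\psi_0$ resolves $j$-slices. Our goal is a polarization that resolves $0$-slices. The first step is a form of Mumford's regularity argument.

\begin{lemma}\label{lem:vanishing}
Suppose that $\psi$ resolves $j$-slices, with $j\ge1$. Work over a standard logarithmic point. Let $G$ be a generic $(j-1)$-slice, and let $\psi'$ be the sum of $\psi+g_1+\dots+g_{j-1}$ and any concave piecewise linear function. If $G$ is defined on $\cX$ and $\pi:\cX\to\cX_{\psi'}$ is the contraction, then $R^{>0}\pi_*G=0$.
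\end{lemma}

\begin{proof}
Let $\cP$ be a refinement of $\psi'$ to which $G$ is adapted. By Lemma~\ref{lem:toric}, we may refine $\cX$ as needed.

\emph{Step 1: if $w$ is not a vertex of $\cP$, then $G_w$ is invariant under $T=T_w(\psi')$.}
Choose a cocharacter $v$ parallel to the cell of $\cP$ that contains $w$, and an index $i$ with $v_i\ne0$. Then $v$ lies in $T$, and $G_w$ is $v$-invariant. Let $T'$ be the identity component of the kernel of $x_i$ on $T$.

Slice $G$ once more, by a generic section $a+b\,x_i/y$ at level $w_i$. By hypothesis the result is $T'$-invariant on $O_w$. On $\{ab\ne0\}\subset O_w$, the function $-b\,x_i/a$ is $T'$-invariant and has non-zero weight for $v$. So $G_w$ is flat over $\Gm$ via this function, and all its fibers are $v$-translates of the slice. Being flat over a reduced base with $T'$-invariant fibers, $G_w$ is $T'$-invariant on $\{ab\neq0\}$. This open set is invariant and contains the associated points of $G_w$, so the invariance holds on all of $O_w$. Since $T'$ and $v$ generate $T$, the claim follows.

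\emph{Step 2: vanishing after a twist.}
For each vertex $w$ of $\cP$ and each $i$, let $H_{i,w}=L(-g_{i,w})$ be the moving bundle in direction $i$ at level $w_i$. Every vertex of $\cP$ is a vertex of $\psi''=\psi'+\sum g_{i,w}$. So $G$ is adapted to $\psi''$ by Step 1, and it descends to $\cX_{\psi''}$ by (Q2). The product $N_0$ of all the $H_{i,w}$ is ample on $\cX_{\psi''}$ relative to $\cX_{\psi'}$. Hence $R^{>0}\pi_*(G\otimes N_0^{e})=0$ for $e\gg0$.

\emph{Step 3: removing the twist.}
Let $N$ be a product of powers of the $H_{i,w}$, with non-negative exponents. Let $H=L(-g)$ be one of the $H_{i,w}$, and put $N'=N\otimes H$. It suffices to show that $R^{>0}\pi_*(G\otimes N')=0$ implies $R^{>0}\pi_*(G\otimes N)=0$.

The question is local on $X$. So we may choose a generic section $s=a+b\,x_i/y$ of $H$ and assume that $a$ and $b$ vanish nowhere. Consider
\[0\to G\otimes N\xrightarrow{\ s\ }G\otimes N'\to G_1\otimes N'\to0 .\]
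Factor $\pi$ as $\cX\xrightarrow{\pi_1}\cX_{\psi'+g}\xrightarrow{\pi_2}\cX_{\psi'}$. The slice $G_1$ is a generic $j$-slice, so it is the pullback of a logarithmically flat quotient $G_1^\flat$ on $\cX_{\psi'+g}$. This quotient is supported on the zero scheme $\Sigma$ of $s$. The function $x_i/y$ makes $\cX_{\psi'+g}$ finite over $\cX_{\psi'}\times\PP^1$, and $\Sigma$ is the preimage of the graph of $-a/b$. So $\Sigma$ is finite over $\cX_{\psi'}$.

By Lemma~\ref{lem:toric}, $R\pi_{1*}(G_1\otimes N')=G_1^\flat\otimes\pi_{1*}N'$. Therefore $R^{>0}\pi_*(G_1\otimes N')=0$. Moreover, the composition
\[\pi_*(N')^{\oplus k}\to\pi_{2*}(\pi_{1*}N'|_\Sigma)^{\oplus k}\to\pi_*(G_1\otimes N')\]
is surjective. The first map is onto because $R^1\pi_*N=0$, and the second because $\Sigma$ is finite over $\cX_{\psi'}$. This composition factors through $\pi_*(G\otimes N')$. The long exact sequence now gives $R^{>0}\pi_*(G\otimes N)=0$.
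\end{proof}

\subsection{Determinants of slices}
Suppose that $(\psi,\cL)$ resolves $j$-slices, with $j\geq 0$. Fix a tuple $\nu$ of $j$ types, and let $J$ index its moving types. Their parameters $y_l$ are universal over $(\PP^1)^J\times S$. Choose an alteration
\[\cY_\nu\to(\PP^1)^J\times S\]
over which there is a flat expansion $f:\cX\to\cY_\nu$ that carries $F$ and refines $\psi+g_1+\dots+g_j$. We also require that Lemma~\ref{lem:monomials} apply to this last polarization, and we let $A$ and $\cN$ be the resulting bundles. For an integer $n$, define
\[\Lambda_\nu=\det Rf_*\Big(F\otimes A^n\otimes\prod_{l=1}^j(1-H_l^{-1})\Big).\]
This denotes the evident alternating product of determinants of cohomology.

We choose $n$ so large that there are constructible sets
\[\Omega\subset\cY_\nu\times\prod_lV_l,\qquad \Omega_l\subset\cY_\nu\times\prod_{l'\ne l}V_{l'},\]
dense in every fiber over $\cY_\nu$, on which the sections form a regular sequence and the slice $G$ has the following properties.
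\begin{enumerate}
\item[(a)] On $\Omega$, we have $H^{>0}(G\otimes A^n)=0$. The map $(\Sym^n\cN)^{\oplus k}\to H^0(G\otimes A^n)$ is surjective, and its kernel generates the kernel of $(A^n)^{\oplus k}\to G\otimes A^n$.
\item[(b)] On $\Omega_l$, we have $H^{>0}(G\otimes A^n)=H^{>0}(G\otimes A^n\otimes H_l^{-1})=0$.
\end{enumerate}
Such an $n$ exists. At one geometric point of $\cY_\nu$, the generic $j$-slice descends to the expansion that $A$ embeds, so (a) holds for $n\gg0$ by Serre's theorems. Likewise (b) follows from Lemma~\ref{lem:vanishing}, since $H_l$ also descends to that expansion. These bounds spread out from the generic point of any irreducible closed substack, and we conclude by noetherian induction.

\begin{lemma}\label{lem:nef}
The line bundle $\Lambda_\nu$ is nef. More precisely, let $C\to\cY_\nu$ be a curve, and let $G$ be the slice of $F_C$ by generic $s\in\prod V_l$. Put $\cV=f_*(G\otimes A^n)$. If $\deg_C\Lambda_\nu=0$, then $\cV$ is locally free of degree $0$, and it is a quotient of $(\Sym^n\cN)^{\oplus k}$.
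\end{lemma}

\begin{proof}
For generic $s$, the sections form a regular sequence on the total space over $C$. So the Koszul complex resolves $G$, and $\Lambda_\nu|_C=\det Rf_*(G\otimes A^n)$. We claim that $R^{>0}f_*(G\otimes A^n)=0$. For $j=0$ this is (a), so let $j\geq1$.

Let $B_l\subset C\times\prod V_{l'}$ be the preimage of the closure of the complement of $\Omega_l|_C$. It is a proper closed subset that contains no fiber over $C$. A divisor contained in every $B_l$ would be invariant under translation by every $V_l$, and would therefore be a fiber over $C$. So $\bigcap_l B_l$ has codimension at least two, and it misses $C\times\{s\}$ for generic $s$.

Thus for each $z\in C$ there is an $l$ such that the sections other than $s_l$ give a point of $\Omega_l$. Let $G'$ be the corresponding slice of $F_z$. The derived fiber of $G$ at $z$ is the cone of $s_l:G'\otimes H_l^{-1}\to G'$. By (b), its twist by $A^n$ has no cohomology in positive degrees. This proves the claim, and so $\deg\Lambda_\nu=\deg\cV$.

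The bundle $(\Sym^n\cN)^{\oplus k}$ is a sum of line bundles of non-negative degree. By (a), it maps onto $\cV$ at the generic point of $C$. Let $\cV'$ be its image. Then
\[\deg\cV=\deg(\cV'/\text{torsion})+\mathrm{length}(\text{torsion of }\cV')+\mathrm{length}(\cV/\cV'),\]
and all three terms are non-negative.
\end{proof}

\subsection{The inductive step}
The bundles $A$ and $H_l$ depend only on the levels $c_l$, so $\Lambda_\nu$ is linearized for the torus $\Gm^J$ acting on $\cY_\nu$. After an alteration of $S$, the stack $\cY_\nu$ is a flat family of broken toric stacks over $S$. We use the standard description of linearized line bundles on such a family; compare \cite[\S2]{Ale}. The weights of a power of $\Lambda_\nu$ at the fixed points of the fibers are locally constant, and they are the slopes of a piecewise linear function $\varphi_\nu$ of the levels. Twisting by $\varphi_\nu$ kills all weights, so the result descends to $S$. Thus a power of $\Lambda_\nu$ equals $\cL_\nu(-\varphi_\nu)$ for a line bundle $\cL_\nu$ on $S$.

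Since $\Lambda_\nu$ is nef, $\varphi_\nu$ is concave. Let $i_l$ be the direction of the moving type $\nu_l$, and put
\[\psi_\nu(x)=\varphi_\nu\big((x_{i_l})_{l\in J}\big).\]
Then $(\psi_\nu,\cL_\nu)$ is a polarization, as its line bundle is pulled back along $(\PP^1)^r\to(\PP^1)^J$.

\begin{proposition}\label{prop:step}
Suppose that $\psi$ resolves $j$-slices, with $j\ge1$. Then $\psi^+=\psi+\sum_\nu\psi_\nu$ resolves $(j-1)$-slices, where the sum runs over all tuples of $j$ types.
\end{proposition}

\begin{proof}
Work over a standard logarithmic point, and let $G$ be a generic $(j-1)$-slice. Let $w$ be a rational point, and let $v\neq 0$ be a cocharacter of $T_w(\psi^++g_1+\dots+g_{j-1})$. We must show that $G_w$ is $v$-invariant. Finitely many pairs $(w,v)$ suffice, so we may take $G$ generic for the given pair.

A moving type whose level does not pass through $w$ can be replaced by a fixed type without changing $G_w$. So assume that all levels pass through $w$. Then $v_{i_l}=0$ for each moving type. Choose $i$ with $v_i\ne0$. We may assume that $v_i>0$ and that $v$ is sufficiently divisible. Let $\nu$ be our tuple followed by the moving type in direction $i$.

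\emph{Step 1: a curve of degree zero.}
Keep the parameters of the first $j-1$ types, and let $y_j=z^{v_i}y$, where $y$ has level $w_i$ and $z\in\Gm$. This extends to a map $\PP^1\to\cY_\nu$. The degree of $\Lambda_\nu$ on it is a multiple of the change of slope of $\varepsilon\mapsto\psi_\nu(w+\varepsilon v)$ at $\varepsilon=0$. The sum $\psi^+$ is affine along $v$ near $w$, and its summands are concave. So each summand is affine along $v$ near $w$, and the degree is zero.

\emph{Step 2: the relations are constant.}
Let $\widetilde G$ be the $j$-slice over this $\PP^1$, with last section $a+b\,x_i/y_j$. By Lemma~\ref{lem:nef}, $\cV=f_*(\widetilde G\otimes A^n)$ is a quotient of degree zero of a sum of line bundles of non-negative degree. So $\cV$ is trivial. The summands of positive degree map to zero, and the others map by constants.

Choose frames of the $\cL_u$ over $\Gm$ that extend over $\PP^1$ whenever $\deg\cL_u=0$. In these frames, the kernel $\mathcal R$ of $(\Sym^n\cN)^{\oplus k}\to\cV$ does not depend on $z\in\Gm$.

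\emph{Step 3: the embedding is equivariant on $O_w$.}
The monomials that do not vanish on $O_w$ are those $x^u$ with $u$ in the cell dual to $w$. Move the last level to $w_i+\varepsilon v_i$ and the point to $w+\varepsilon v$, for small $\varepsilon$ of either sign. Near the moving point, $\psi+g_1+\dots+g_j$ changes only by a constant. So the dual cell does not change, and for $u,u'$ in it,
\[\gamma_u-\gamma_{u'}=\text{constant}-\varepsilon\langle u-u',v\rangle .\]
Hence $\cL_u\otimes\cL_{u'}^{-1}$ is trivialized on all of $\PP^1$ by a power of $z$. We may therefore choose the frames in Step 2 so that the ratio of the two monomials is a constant times $x^{u-u'}z^{-\langle u-u',v\rangle}$. The map $\iota_z:O_w\to\PP(\cN)$ then satisfies
\[\iota_z(p)=\iota_1(v(z)^{-1}p).\]

\emph{Step 4: conclusion.}
Let $G^\sharp$ be the quotient of $\cO^{\oplus k}$ on $O_w\times\Gm$ by the relations $\mathcal R$. By Steps 2 and 3, it is invariant under the action $\lambda\cdot(p,z)=(v(\lambda)p,\lambda z)$. In particular it is flat over $\Gm$. It surjects onto the pullback of $\widetilde G$, and by (a) this surjection is an isomorphism over the generic point of $\Gm$. By flatness it is an isomorphism. So the pullback of $\widetilde G$ is invariant.

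Over $\{ab\ne0\}\subset O_w$, the zero scheme of $a+b\,x_i/y_j$ in $O_w\times\Gm$ is an equivariant finite \'etale cover, and $\widetilde G$ is the pullback of $G_w$ to it. Hence $G_w$ is $v$-invariant on $\{ab\neq0\}$. This open set contains the associated points of $G_w$, so $G_w$ is $v$-invariant.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:positive}}
Start from $\psi_0$ and apply Proposition~\ref{prop:step} repeatedly. After an alteration of $S$, we obtain a polarization $(\psi,\cL)$ that resolves $0$-slices. So $F$ descends to $\cX_\psi$. Let $\gamma_u$, $\cL_u$, $\cN$ and $A$ be as in Lemma~\ref{lem:monomials}. By Lemma~\ref{lem:nef} for $j=0$, the bundle $\Lambda=\det f_*(F\otimes A^n)$ is nef. Put
\[\theta=\Lambda\otimes\bigotimes_u\cL_u .\]

Let $U$ be the set of exponents, and consider $\gamma=(\gamma_u)$ as a linear function on $S$ with values in $\RR^U/\RR(1,\dots,1)$. We claim that $\gamma$ is injective on the span of every cone of $S$. At a geometric point $s$, the torus $\mathrm{Hom}(\overline M_s^{\mathrm{gp}},\Gm)$ acts on the logarithmic structure. The subtorus on which all $\gamma_u-\gamma_{u'}$ are trivial acts trivially on $\cX_{\psi,s}$, so it fixes the logarithmic quotient. Since $S\to\Quot(X|D)$ is a monomorphism, the elements of this subtorus come from automorphisms of the point $s$ of $S$. There are finitely many of these, so the subtorus is trivial. This proves the claim.

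Choose a projective simplicial fan $\Xi$ in $\RR^U/\RR(1,\dots,1)$ such that the image of every cone of $S$ is a union of cones of $\Xi$. Let $S'\to S$ be the induced modification, followed by a root construction that makes the characteristic monoids free. Each cone of $S'$ maps isomorphically, up to lattices, onto a cone of $\Xi$. Let $\eta$ be the line bundle on $S'$ given by the support function of an ample bundle on the toric variety of $\Xi$.

Consider a map $\PP^1\to S'$. We have $\deg\theta\geq0$, so suppose that $\deg\theta=0$. Then $\Lambda$ and all $\cL_u$ are trivial on $\PP^1$, and hence so are all $\cO(\gamma_u-\gamma_{u'})$. Trivializing them lifts the map to the toric variety of $\Xi$. So $\deg\eta\ge0$, with equality only if the lift is constant.

Suppose that the lift is constant. Then the characteristic monoid is constant along $\PP^1$, and all its line bundles are trivial. So the logarithmic structure is pulled back from a logarithmic point $s$, and $\cX_\psi\subset\PP(\cN)$ is a constant family. The bundle $f_*(F\otimes A^n)$ is a quotient of degree zero of a trivial bundle, so this quotient is constant. By (a), $F$ is constant too. Thus $\PP^1\to\Quot(X|D)$ factors through $s$. Since $S'\to\Quot(X|D)$ is a monomorphism, $\PP^1\to S'$ is constant.

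Finally, suppose that $\Gm$ acts, and choose a linearization of $L$. Every line bundle above is built from $L$, $F$ and linear functions by tensor products, determinants of cohomology and descent. So all of them are equivariant. \qed

\section{Logarithmic Quot spaces via weighted flips}\label{sec:flips}

\subsection{Weighted flips}

\begin{definition}\label{def:flip}
Let $V$ be a separated Deligne--Mumford stack of finite type with a $\Gm$-action and proper fixed locus $Z$. Let $Z^+$ and $Z^-$ be the sets of points that have a limit in $V$ as $\lambda\to0$ and as $\lambda\to\infty$ respectively. Suppose that they are closed and that $Z^+\cap Z^-=Z$. We then say that
\[M_-=[(V\smallsetminus Z^+)/\Gm]\quad\text{and}\quad M_+=[(V\smallsetminus Z^-)/\Gm]\]
are related by a \emph{weighted flip with center $Z$}.
\end{definition}

The flip removes $[(Z^-\smallsetminus Z)/\Gm]$ and inserts $[(Z^+\smallsetminus Z)/\Gm]$. When $V$ is singular, these loci may contain irreducible components. The name is justified by the next lemma. Weighted blow-ups are understood in the sense of Quek--Rydh \cite{QR}, as the stacky Proj of a Rees algebra.

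\begin{lemma}\label{lem:flip}
There are weighted blow-ups of $M_-$ and $M_+$, centered on these two loci, that are isomorphic to each other.
\end{lemma}

\begin{proof}
By \cite[Theorem 4.1]{AHR}, after reparametrizing the action, every fixed point has an equivariant \'etale chart $\Spec R\to V$. Let $R_m$ be the space of functions with $\phi(\lambda\xi)=\lambda^m\phi(\xi)$.

We first arrange that the preimage of $Z^+$ is the zero set of $R_{<0}$. It certainly contains that zero set. Let $B$ be the closure of the remaining points of the preimage, and suppose that $B$ contains a fixed point. Choose an arc from one of the remaining points to this fixed point. Translate it by the least positive rational power of the uniformizer that makes some function of negative weight a unit. The new special point is not fixed, and all functions of positive weight vanish on it. So it maps to $Z^-\smallsetminus Z$. It also maps to the closed set $Z^+$, which is a contradiction. Hence $B$ misses the fixed locus, and we can remove it by inverting an invariant function. We treat $Z^-$ in the same way.

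Let $J_n^+$ be the ideal generated by $R_{\le-n}$, and let $J^-_n$ be the ideal generated by $R_{\ge n}$. Their completions at fixed points do not depend on the chart. On the overlap of two charts, every point over $Z^\pm$ flows to a fixed point, because $V$ is separated. So the ideals agree on overlaps. Extending them by the unit ideal, we obtain invariant Rees algebras $J^\pm_\bullet$ on $V$ that are supported on $Z^\pm$.

In a chart, the extended Rees algebras are
\[R[s,\ R_{-m}s^{-m}:m>0]\qquad\text{and}\qquad R[s,\ R_ms^{-m}:m>0].\]
The automorphism of $R[s^{\pm1}]$ that multiplies $R_m$ by $s^{-m}$ carries the first onto the second. It is given by the action of $s$, so it is globally defined. It identifies the two actions of $\Gm^2$, up to an automorphism of the group.

The blow-up of $M_+$ along $J_\bullet^+$ is the quotient by $\Gm^2$ of an open set in the spectrum of the first algebra. That open set is where neither the $R_m$ nor the $R_{-m}s^{-m}$, for $m>0$, all vanish. The automorphism carries it to the corresponding open set for $J^-_\bullet$, whose quotient is the blow-up of $M_-$.
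\end{proof}

\subsection{Main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:ends}, finitely many components of $\sB$ account for $\sQ$ and $\sQ'$. Let $\cB$ be a proper model of their union. Enlarge $\sQ$ and $\sQ'$ to be its two ends. The Hilbert polynomial with respect to an ample bundle on $X$ is locally constant on $\sB$, so no new polynomials appear.

By Proposition~\ref{prop:cobordism}, Theorem~\ref{thm:positive} applies to $\cB$ and the pair $(W|\partial W)$. After replacing $\cB$ by an alteration, we obtain equivariant line bundles $\theta$ and $\eta$. Their weights are constant on each fixed component. After reparametrization, a non-trivial orbit extends to a non-constant map from $\PP^1$. The degree of an equivariant line bundle on this map is a positive multiple of the difference of its weights at the two ends, up to a universal sign. So the pair of weights is strictly monotone along every arrow $Z\to Z'$, in the lexicographic order. Hence the action is acyclic.

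We can therefore list the members $Z_1,\dots,Z_\ell$ of $\cS'\smallsetminus\cS^{\log}$ so that every
\[\cS_i=\cS^{\log}\cup\{Z_1,\dots,Z_i\}\]
is a lower set. Put $M_i=[\cB_{\cS_i}/\Gm]$. These stacks are proper and Deligne--Mumford by Lemma~\ref{lem:chamber}. Part (1) is Proposition~\ref{prop:ends}.

All $M_i$ are open in $[\cB|_{\A^1}/\Gm]$. A quotient on $X$ that is transverse to $D$ gives a point $\xi\in\cB^{\tr}$ over $t=1$. It has $\xi_0\in\cS^{\log}$, and $\xi_\infty$ lies over $\infty$. So it lies in every chamber $\cB_{\cS_i}$, which proves (2).

For (3), let
\[V_i=\{\xi:\ \xi_0\in\cS_i,\ \xi_\infty\notin\cS_{i-1}\}.\]
This set is open by Lemma~\ref{lem:chamber}, and its fixed locus is $Z_i$. The complements of $Z_i^+$ and $Z_i^-$ in $V_i$ are the open sets $\cB_{\cS_{i-1}}$ and $\cB_{\cS_i}$. By acyclicity, $Z_i^+\cap Z_i^-=Z_i$. So $M_{i-1}$ and $M_i$ are related by a weighted flip with center $Z_i$, and Lemma~\ref{lem:flip} applies.
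\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Apply Theorem~\ref{thm:main} to $D_1,\dots,D_r$ in turn. Any two models of the same space have a common alteration. When the boundary is empty, the only model is Grothendieck's Quot scheme.
\end{proof}

\section{Wall-crossing for Donaldson--Thomas invariants}\label{sec:DT}

Let $X$ be a threefold and $E=\cO_X$. Fix the class $\beta$ and the Euler characteristic $\chi$ of a subscheme of dimension at most one. These are locally constant on $\sB$. By \cite{MR24}, they determine finitely many components of $\Quot(X|D)$ and of $\Quot(X|D')$, which we take as $\sQ$ and $\sQ'$.

Let $f$ denote the universal expansion and $I$ the universal ideal sheaf. Maulik and Ranganathan show that $Rf_*R\mathcal Hom(I,I)_0$ defines a perfect obstruction theory relative to the Artin fan. This holds for pairs \cite{MR24} and for simple normal crossings degenerations \cite{MR25}, and the resulting virtual classes are compatible with changes of model. A \emph{descendent class} is $f_*(\mathrm{ch}_a(I)\cdot\delta)$ for some $\delta\in H^*(X)$. The invariant $\langle\alpha\rangle^{X|D}_{\beta,\chi}$ is the integral of a product $\alpha$ of such classes against the virtual class.

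\begin{proof}[Proof of Theorem~\ref{thm:DT}]
The model $\cB$ from the proof of Theorem~\ref{thm:main} has free characteristic monoids, so its Artin fan is smooth. The theory for the degeneration $W|_{\A^1}\to\A^1$ thus gives an equivariant perfect obstruction theory on $\cB|_{\A^1}$. It induces one on each $M_i$. It also induces a virtual class and a virtual normal bundle $N_i^{\vir}$ on each $Z_i$.

Since $[\A^1/\Gm]$ is logarithmically \'etale, the theory on $M_i$ is the one given by $Rf_*R\mathcal Hom(I,I)_0$ relative to the Artin fan of $M_i$. For $i=0$ and $i=\ell$, the universal expansion and ideal sheaf are those of a model of $\sQ$ and of $\sQ'$. So the two ends carry the virtual classes of \cite{MR24}. Descendent classes are defined equivariantly on $\cB$, and they restrict to the usual ones at both ends.

Now let $\Gm$ act diagonally on $\cB\times\PP^1$. The fixed components $Z\times0$ with $Z\in\cS_i$ and $Z\times\infty$ with $Z\in\cS_{i-1}$ form a lower set. Its chamber is
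\[(V_i\times\PP^1)\smallsetminus(Z_i^-\times0\ \cup\ Z_i^+\times\infty).\]
The quotient of this chamber is the master space of the $i$-th flip, and it is proper by Lemma~\ref{lem:chamber}. The residual $\Gm$-action on it has fixed loci $M_{i-1}$, $M_i$ and $Z_i$.

Virtual localization on the master space gives the wall-crossing formula of Kiem--Li \cite{KL}; see \cite[\S4]{AKLPR} for a version that needs no global embedding or resolution. It reads
\[\int_{[M_i]^{\vir}}\alpha-\int_{[M_{i-1}]^{\vir}}\alpha=\Res_{z=0}\int_{[Z_i]^{\vir}}\frac{\alpha}{e(N_i^{\vir})}.\]
Here $z$ is the equivariant Euler class of $T_0\A^1$. As usual for stacks, $Z_i$ is the fixed substack of a reparametrized action, and the weights may be fractional. Summing over $i$ proves the theorem.
\end{proof}

\begin{thebibliography}{AKLPR}

\bibitem[AHR]{AHR} J.~Alper, J.~Hall and D.~Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020).

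\bibitem[AKLPR]{AKLPR} D.~Aranha, A.~Khan, A.~Latyntsev, H.~Park and C.~Ravi, \emph{Virtual localization revisited}, arXiv:2207.01652.

\bibitem[Ale]{Ale} V.~Alexeev, \emph{Complete moduli in the presence of semiabelian group action}, Ann. of Math. 155 (2002).

\bibitem[AS]{AS} V.~Arena and T.~D.~Song, with an appendix by D.~Ranganathan, \emph{Logarithmic Hilbert schemes of curves as weighted blow-ups and their integral Chow rings}, arXiv:2605.17922.

\bibitem[BBS]{BBS} A.~Bia\l ynicki-Birula and A.~J.~Sommese, \emph{Quotients by $\mathbb C^*$ and $SL(2,\mathbb C)$ actions}, Trans. Amer. Math. Soc. 279 (1983).

\bibitem[GHH]{GHH} M.~Gulbrandsen, L.~Halle and K.~Hulek, \emph{A GIT construction of degenerations of Hilbert schemes of points}, Doc. Math. 24 (2019).

\bibitem[GKZ]{GKZ} I.~Gelfand, M.~Kapranov and A.~Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

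\bibitem[KH21]{KH21} P.~Kennedy-Hunt, \emph{Logarithmic Pandharipande--Thomas spaces and the secondary polytope}, preprint, 2021.

\bibitem[KH23]{KH} P.~Kennedy-Hunt, \emph{The logarithmic Quot space: foundations and tropicalisation}, arXiv:2308.14470.

\bibitem[KHR]{KHR} P.~Kennedy-Hunt and D.~Ranganathan, \emph{Logarithmic Quot spaces, boundedness, and K-tropicalizations}, arXiv:2508.08175.

\bibitem[KL]{KL} Y.-H.~Kiem and J.~Li, \emph{A wall crossing formula of Donaldson--Thomas invariants without Chern--Simons functional}, arXiv:0905.4770.

\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Projectivity of complete moduli}, J. Differential Geom. 32 (1990).

\bibitem[LW]{LW} J.~Li and B.~Wu, \emph{Good degeneration of Quot-schemes and coherent systems}, Comm. Anal. Geom. 23 (2015).

\bibitem[Mol]{Mol} S.~Molcho, \emph{Universal stacky semistable reduction}, Israel J. Math. 242 (2021).

\bibitem[MP]{MP} D.~Maulik and R.~Pandharipande, \emph{A topological view of Gromov--Witten theory}, Topology 45 (2006).

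\bibitem[MR24]{MR24} D.~Maulik and D.~Ranganathan, \emph{Logarithmic Donaldson--Thomas theory}, Forum Math. Pi 12 (2024).

\bibitem[MR25]{MR25} D.~Maulik and D.~Ranganathan, \emph{Logarithmic enumerative geometry for curves and sheaves}, arXiv:2311.14150.

\bibitem[Mum]{Mum} D.~Mumford, \emph{Lectures on curves on an algebraic surface}, Princeton University Press, 1966.

\bibitem[QR]{QR} M.~H.~Quek and D.~Rydh, \emph{Weighted blow-ups}, preprint.

\bibitem[Tha]{Tha} M.~Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. 9 (1996).

\bibitem[W\l o]{Wlo} J.~W\l odarczyk, \emph{Birational cobordisms and factorization of birational maps}, J. Algebraic Geom. 9 (2000).

\end{thebibliography}

\end{document}
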